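\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\e}{\varepsilon}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sor}{S_{\mathrm{or}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\begin{document}

\title{Branching all $4$-manifolds over a single surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a smoothly embedded closed surface in $S^4$ over which every closed oriented smooth $4$-manifold is a branched cover. This is the $4$-dimensional analogue of Thurston's universal link. The surface has four components, which is the least possible number. For the manifolds of signature zero, among them all open books, there is an orientable such surface with three components. As a consequence, one fixed collection of curves on the $2$-sphere lifts to trisection diagrams of all closed oriented $4$-manifolds.
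\end{abstract}

\maketitle

\section{Introduction}

This article is about obtaining all closed $4$-manifolds, together with trisections of them, by lifting one fixed picture. We begin with the notions involved.

\subsection{Branched covers}
Let $W$ be a closed oriented $4$-manifold. A map $p\colon W\to S^4$ is a \emph{branched cover} if near every point it has the form $(z,w)\mapsto(z^k,w)$ in oriented complex coordinates. The number $k\geq1$ is the \emph{local degree}, and the image of the points with $k\geq 2$ is the \emph{branch set}. An embedded closed surface $S\subset S^4$, possibly disconnected and non-orientable, is \emph{universal} if every closed connected oriented $4$-manifold is a branched cover with branch set $S$.

Universal branch sets exist in lower dimensions. Every closed oriented surface covers $S^2$ with three branch values, and Thurston~\cite{Th82} found a link in $S^3$ over which every closed oriented $3$-manifold is branched. Whether there is a universal surface in $S^4$ has remained open, see~\cite{IP02,PZ05} and the problem list~\cite{BKR26}.

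\subsection{Open books and trisections}
In dimension three, branched covers are a common source of open books and Heegaard splittings: one puts the branch link in braid or bridge position and lifts the standard decomposition of $S^3$. In dimension four the role of Heegaard splittings is played by the \emph{trisections} of Gay and Kirby~\cite{GK16}, which encode a $4$-manifold by three systems of curves on a surface. Kegel and Schm\"aschke~\cite{KS23} showed how to obtain such a diagram from the page and the monodromy of an open book. However, open books reach only a restricted class of $4$-manifolds, since their signature vanishes, and so does their simplicial volume~\cite{Ka25}. A universal surface gives a monodromy description of \emph{all} $4$-manifolds, in which the geometric data are fixed and only finitely many permutations vary.

\subsection{Main result}

\begin{thm}\label{thm:A}\leavevmode
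\begin{enumerate}
\item There is a universal surface $S\subset S^4$ with four components.
\item There is an orientable surface $\Sor\subset S^4$ with three components such that a closed connected oriented $4$-manifold is a branched cover with branch set $\Sor$ if and only if its signature vanishes.
\item In both statements the number of components is minimal, even if the branch sets are only required to be contained in the surface.
\end{enumerate}
Moreover, in \textup{(1)} and \textup{(2)} two of the components form a trivial link of $2$-spheres, and the local degrees can be bounded independently of the manifold.
\end{thm}

The proof uses a compactness argument. It does not provide a drawing of $S$ or an estimate for the genera of the remaining components.

In Section~\ref{sec:ex} we deduce that there is a universal trisection diagram on the $2$-sphere. We also show that all local degrees can be made at most two at the price of exactly one more component.

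\subsection{Previous work}
Alexander~\cite{Al20} proved that every closed oriented triangulated $n$-manifold covers $S^n$ with branching over the codimension-$2$ skeleton of a simplex. This branch set is fixed but singular. In dimension three, Thurston's link was followed by the universal knots of Hilden, Lozano and Montesinos~\cite{HLM85}.

In dimension four, Piergallini~\cite{Pi95} represented every closed oriented manifold as a $4$-fold cover of $S^4$ branched over an immersed surface, and Iori and Piergallini~\cite{IP02} removed the double points by adding a fifth sheet. There the degree is fixed and the surface depends on the manifold. The result closest to Theorem~\ref{thm:A} is due to Piergallini and Zuddas~\cite{PZ05}. They constructed a ribbon surface in $D^4$ that is universal for oriented $4$-dimensional handlebodies with handles of index at most two. It is known from Viro's signature formula~\cite{Vi84} that a universal surface in $S^4$ can be neither orientable nor connected, cf.~\cite{IP02,PZ05}. We repeat this argument as part of the proof of~(3).

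The constructions in~\cite{HLM85,PZ05} start from a cover of small degree and simplify a diagram of its branch set. We do not use diagrams. Our main tool is the wrinkling theorem of Eliashberg and Mishachev~\cite{EM97}, which belongs to the theory of folded maps developed by Eliashberg and Gromov, see~\cite{Gr86}. The principle that all manifolds of one dimension can be built from finitely many local models appears in the work of Cooper and Thurston~\cite{CT88}. The idea of spending extra sheets to remove double points in pairs comes from~\cite{IP02}. We need a different procedure, because the change of the surface must not depend on the cover.

\subsection{Outline and organization of the paper}
The idea is easiest to see one dimension lower. A closed oriented $3$-manifold is parallelizable, so it has a map to $S^3$ whose only singularities are wrinkles. Each wrinkle can be traded for a circle of branch points. We build the map chart by chart, in a bounded number of rounds and with uniform estimates. Then finitely many local recipes suffice for all manifolds, so only finitely many circles in $S^3$ ever occur. In general position they are disjoint, and they form a link over which every $3$-manifold is branched.

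Two new problems appear in dimension four. The classes $w_2$ and $p_1$ obstruct the existence of a wrinkled map, and we compensate for them by branching along a characteristic surface. More seriously, the finitely many surfaces now intersect. We remove the intersections by attaching tubes. This changes a cover by surgeries on circles. We lead the tubes around two auxiliary spheres whose monodromy creates $S^1\times S^3$-summands, so that the surgeries do nothing but cancel these summands.

Section~\ref{sec:background} contains the background and the elementary operations on covers. Theorem~\ref{thm:A} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:ex} contains the applications.

\begin{convention}
Manifolds and maps are smooth, and $4$-manifolds are oriented. Surfaces need not be orientable. We write $\nu F$ for a closed tubular neighborhood of a surface $F$, and $e(F)\in\Z$ for its normal Euler number. Loops act on the sheets of a cover from the right.
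\end{convention}

\section{Background}\label{sec:background}

\subsection{Branched covers}
Let $p\colon W\to S^4$ be a branched cover of degree $d$ whose branch set lies in an embedded surface $S$. Every component $R$ of $p^{-1}(S)$ covers a component of $S$ with some degree $d_R$, and $p$ has a constant local degree $k_R$ along $R$. Over each component of $S$ we have $\sum k_Rd_R=d$. Moreover,
\begin{align}
k_R\,e(R)&=d_R\,e(p(R)),\label{eq:e}\\
\chi(W)&=2d-\sum_R (k_R-1)\,d_R\,\chi(p(R)),\label{eq:chi}\\
\sigma(W)&=-\frac13\sum_R(k_R^2-1)\,e(R).\label{eq:sigma}
\end{align}
The first two formulas are elementary, and the third is due to Viro~\cite{Vi84}.

An \emph{arrangement} $\A$ is a finite family of closed connected embedded surfaces in $S^4$ that are pairwise transverse and have no triple points. Its double points are called \emph{nodes}, and its union is denoted by $|\A|$. A \emph{cover over $\A$} is a branched cover $Y\to S^4$, with $Y$ possibly disconnected, whose branch set lies in $|\A|$ and whose local degrees are at most two.

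For such a cover, a meridian of a member of $\A$ acts on the sheets as a product of disjoint transpositions. Their number is the \emph{multiplicity} of that member. Since the cover has the form $(z^k,w)$ also at the points over a node, we have the following property.
\begin{equation}\label{eq:disjoint}
\text{The two meridians at a node move disjoint sets of sheets.}
\end{equation}
Adding a \emph{trivial sheet} means taking the disjoint union with the identity map of~$S^4$.

\subsection{Tubes and necks}
Let $\gamma$ be an embedded arc that meets $|\A|$ exactly in its endpoints. If these are not nodes, then a regular neighborhood of $\gamma$ can be identified with $D^3\times[0,1]$ so that $|\A|$ meets it in two disjoint cones over $H\times\{0\}$ and $H\times\{1\}$, where $H\subset \Int D^3$ is an unknot. If both endpoints are nodes between the same two members $A$ and $C$, then the same holds with $H$ a Hopf link, one component of which belongs to $A$ at both ends. Replacing the two cones by $H\times[0,1]$ is called attaching a \emph{tube} or a \emph{double tube}, respectively. A double tube removes two nodes and does not join $A$ to $C$. If the members are oriented, a tube can be attached compatibly with the orientations, and so can a double tube between nodes of opposite signs.

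Let $p\colon Y\to S^4$ be a branched cover with branch set in $|\A|$ and with local degrees at most two over the endpoints of $\gamma$. We call $\gamma$ \emph{admissible} if transporting sheets along $\gamma$ takes the transpositions of each meridian at the initial point bijectively to those of the corresponding meridian at the terminal point. Each of these transpositions then gives a circle in $p^{-1}(\gamma)$, made of two lifts of $\gamma$.

\begin{lem}\label{lem:tube}
Attach tubes and double tubes along disjoint admissible arcs. Then $p$ can be changed over the neighborhoods of the arcs into a branched cover whose branch set lies in the new surface. The new total space is obtained from $Y$ by surgery, with some framings, on all circles lying over the arcs.
\end{lem}

\begin{proof}
Admissibility says that the cover over $\partial(D^3\times[0,1])$ bounds the product of $[0,1]$ with a cover of $D^3$ branched over $H$. We insert this product. By~\eqref{eq:disjoint}, an orbit of the meridians is either a single sheet or a pair of sheets exchanged by exactly one meridian of $H$. On a single sheet nothing changes. On a pair we remove the double cover of the $4$-ball branched over two trivial disks. This is $S^1\times D^3$, and its core is the circle over $\gamma$. We insert the double cover branched over $(\text{unknot})\times[0,1]$, which is $S^2\times[0,1]^2$.
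\end{proof}

\begin{lem}\label{lem:cancel}
Suppose that a circle and a $3$-sphere embedded in $Y$ meet transversely in a single point. Then surgery on the circle, with either framing, gives the same manifold as cutting along the sphere and capping off with two balls. The diffeomorphism is the identity outside a regular neighborhood of their union.
\end{lem}

\begin{proof}
The neighborhood is a punctured $S^1\times S^3$, and both operations turn it into a $4$-ball. Every diffeomorphism of $S^3$ extends over the ball~\cite{Ce68}.
\end{proof}

Attaching a \emph{neck} to $Y$ means removing two open balls and gluing in $S^3\times[0,1]$. The next lemma attaches an arbitrary pattern of necks by branching over only two spheres.

Let $Q$ be a ball disjoint from $|\A|$, with the base point $y$ on its boundary. Choose two disjoint balls in the interior of $Q$ and unknotted $2$-spheres $U$ and $V$ in their interiors. Let $u$ and $v$ be based meridians in $Q$, each of which enters its own ball once and avoids the other. We call the loops $v^kuv^{-k}$, for $k=1,\dots,n$, \emph{switches}.

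\begin{lem}\label{lem:switch}
Let $Y\to S^4$ be a cover over $\A$, and let $\tau_1,\dots,\tau_n$ be involutions of its set $I$ of sheets over $Q$. After adding trivial sheets, the cover can be changed over the two balls into a branched cover with branch set in $|\A|\cup U\cup V$ and the following properties.
\begin{enumerate}[(i)]
\item The total space is obtained from $Y$ by attaching one neck for each transposition $(i\ j)$ of each $\tau_k$. It joins the components of $Y$ that contain $i$ and $j$.
\item The lift of the $k$-th switch that starts at $i\in I$ ends at $i\tau_k$. It runs once through the corresponding neck if $i\tau_k\neq i$, and it meets no other neck.
\end{enumerate}
The local degrees are at most two over $U$ and equal to $n+1$ over $V$.
\end{lem}

\begin{proof}
Add trivial sheets so that the sheets are indexed by $I\times\Z/(n+1)$, the old ones being $I\times\{0\}$. Put $\tau_0=\mathrm{id}$ and
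\[
(i,k)\,v=(i,k+1),\qquad (i,k)\,u=(i\tau_k,k).
\]
The $m$-fold cyclic cover of a $4$-ball branched over an unknotted $2$-sphere is $S^4$ with $m$ open balls removed. So the branching over $V$ only forms connected sums of $Y$ with $4$-spheres, and each transposition of $u$ attaches a neck. Property (ii) follows from the formulas.
\end{proof}

\subsection{Wrinkles}
A \emph{formal immersion} of a $4$-manifold $M$ is a pair $(f,\Phi)$ consisting of a map $f\colon M\to S^4$ and an orientation-preserving bundle isomorphism $\Phi\colon TM\to f^*TS^4$. It is \emph{holonomic} where $\Phi=df$.

The \emph{standard wrinkle} is the germ along the unit ball $D\subset\R^3\times\R$ of the map
\[
\omega(x,z)=\big(x,\,z^3+3(|x|^2-1)z\big).
\]
It has folds along the two open hemispheres of $\partial D$, cusps along the equator $\{|x|=1,\ z=0\}$, and no other singularities. It maps $D$ homeomorphically onto the lens
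\[
\Lambda=\big\{|x|\leq1,\ |z|\leq2(1-|x|^2)^{3/2}\big\}.
\]
A map $M\to S^4$ is \emph{wrinkled} if it is a local diffeomorphism outside finitely many disjoint balls, and near each of them it agrees with $\omega$ in suitable charts defined near $D$ and near $\Lambda$. These balls are its \emph{wrinkles}. The image in $S^4$ of the equator of a wrinkle is its \emph{cusp sphere}. Since $\Lambda$ is star-shaped, the germ of a chart along $\Lambda$ extends to a diffeomorphism of $S^4=\R^4\cup\{\infty\}$. In particular, cusp spheres are unknotted.

We use the following two $h$-principles.

\begin{thm}[Smale--Hirsch~\cite{Hi59}]\label{thm:SH}
Let $Z\subset\Int M$ be a compact two-sided hypersurface. A formal immersion that is holonomic near $\partial Z$ can be deformed to one that is holonomic near $Z$. The deformation is fixed near $\partial Z$ and supported in any given neighborhood of $Z$.
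\end{thm}

\begin{thm}[{Eliashberg--Mishachev~\cite[Theorem~1.5A]{EM97}}]\label{thm:EM}
Let $M$ be compact, and let $(f,\Phi)$ be a formal immersion that is holonomic near $\partial M$. Then $(f,\Phi)$ can be deformed, relative to a neighborhood of $\partial M$, to a formal immersion whose underlying map is wrinkled.
\end{thm}

\begin{rem}\label{rem:general}
We may compose a wrinkled map near one wrinkle with a small rotation of $S^4$, and interpolate in a shell on which the map is a local diffeomorphism. By choosing generic rotations, one wrinkle at a time, we can make the cusp spheres of different wrinkles into distinct new members of any given arrangement.
\end{rem}

\begin{lem}\label{lem:trade}
A wrinkled map can be changed in an arbitrarily small neighborhood of a wrinkle so that its singular set in this neighborhood becomes a $2$-sphere, along which the map has the form $(z^2,w)$. This sphere is mapped diffeomorphically onto the cusp sphere.
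\end{lem}

\begin{proof}
We may assume that the map is $\omega\colon D'\to\R^4\subset S^4$, where $D'$ is a round ball slightly larger than $D$. Put
\[
\Delta=(D'\setminus\Int D)\cup_{\omega|_{\partial D}}(S^4\setminus\Int\Lambda),
\]
and map $\Delta$ to $S^4$ by $\omega$ on the first piece and by the inclusion on the second. Near a fold point, the first piece maps to the side of $\partial\Lambda$ that contains $\Lambda$, and the second piece maps to the other side. So the new map is a local homeomorphism there.

The construction commutes with the rotations of $x$. Hence near the equator the new map is the product of $\mathrm{id}_{S^2}$ with a map of surfaces. There the first piece covers the interior of $\Lambda$ twice and its exterior once, and the second piece covers the exterior once more. So the map of surfaces has a simple branch point. We give $\Delta$ the smooth structure pulled back from $S^4$ away from the equator, and that of a double branched cover near the equator.

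The group $\SO(3)$ acts smoothly on $\Delta$. The orbit space is the union of two disks along a boundary arc. It is therefore a disk, and its boundary consists of the arc $\partial D'/\SO(3)$ and an arc of fixed points. Thus $\Delta$ is obtained from a tubular neighborhood $[0,1]\times D^3$ of the fixed arc by attaching a collar to $[0,1]\times S^2$. So $\Delta$ is a smooth $4$-ball, and by~\cite{Ce68} we can identify it with $D'$ relative to a neighborhood of the boundary.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proof}

We prove (1) and (2) together and refer to them as \emph{case} (1) and \emph{case} (2). Throughout, $W$ is closed and connected, and in case (2) it has signature zero. This condition is necessary by~\eqref{eq:e} and~\eqref{eq:sigma}, because an orientable surface in $S^4$ has normal Euler number zero. The proof has the following steps.
\begin{enumerate}[(a)]
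\item We map a neighborhood of a characteristic surface of $W$ to a neighborhood of a fixed surface in $S^4$, and extend this map as a formal immersion.
\item We wrinkle the formal immersion uniformly in $W$. This gives one arrangement over which every $W$ is a cover.
\item We turn this arrangement into an embedded surface by attaching tubes.
\item We show that every $W$ is branched over this surface.
\end{enumerate}
At the end we prove~(3).

\subsection{Characteristic surfaces}
Let $P_\pm\subset S^4$ be the standard projective planes with $e(P_\pm)=\pm2$. We fix disjoint surfaces $B$ and $B'$ in $S^4$ as follows. In case (1), we take
\[
B=\#_4P_-,\qquad B'=P_+\#T^2,
\]
so that $(\chi,e)$ is $(-2,-8)$ for $B$ and $(-1,2)$ for $B'$. In case (2), $B$ is an orientable surface of genus two and $B'$ is empty. We also fix a tubular neighborhood of $B\cup B'$.

For a closed surface $F\subset W$, we call an orientation-preserving map $\nu F\to\nu(B\cup B')$ \emph{standard} if it lies over a surjective covering $F\to B\cup B'$ and has the form $z\mapsto z^2$ on the normal disks.

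\begin{prop}\label{prop:formal}
There are a closed surface $F\subset W$ and a formal immersion of $W\setminus F$ that is holonomic on $\nu F\setminus F$ and agrees there with a standard map. For $W=S^4$ we can arrange that $F$ has degree one over $B$.
\end{prop}

\begin{proof}
We first find a surface $F$ dual to $w_2(W)$ and a surjective covering $\pi\colon F\to B\cup B'$ such that
\begin{equation}\label{eq:conditions}
e(F)=-\sigma(W)\qquad\text{and}\qquad 2e(R)=\deg(\pi|_R)\,e(\pi(R))
\end{equation}
for every component $R$ of $F$. Recall that $w_2(W)$ has integral lifts, that they realize all characteristic vectors of the intersection form, and that their squares are congruent to $\sigma(W)$ modulo $8$, see~\cite{GS99}. Let $G$ be a connected oriented surface dual to such a lift.

In case (2) the intersection form is a sum of hyperbolic planes or of copies of $\langle1\rangle\oplus\langle-1\rangle$, so we can take $e(G)=0$. After adding trivial handles, $G$ has genus $g\geq2$ and covers $B$ with degree $g-1$. We put $F=G$. For $S^4$ we take $g=2$.

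In case (1) choose a large integer $m\equiv-\sigma(W)$ modulo $4$. Then $(m-e(G))/2$ is an integer of the same parity as $m$. So there are positive integers $a,b$ with
\[
a+b=m+\chi(G),\qquad a-b=\tfrac12\big(m-e(G)\big).
\]
The surface $F'=G\,\#\,aP_+\,\#\,bP_-$ is non-orientable, with $\chi(F')=-m$ and $e(F')=m$. It is therefore diffeomorphic to the connected $m$-fold cover of $B'$ induced by a cyclic cover of the torus summand. Let $F$ be the union of $F'$ and $(m+\sigma(W))/4$ copies of $P_+\#3P_-$ placed in disjoint small balls. Each copy has $(\chi,e)=(-2,-4)$, and we map it diffeomorphically to $B$. Then~\eqref{eq:conditions} holds. For $S^4$ we take $G=S^2$ and $m=4$.

Plane bundles with oriented total space over a closed connected surface are classified by their Euler number. Fiberwise squaring maps such a bundle to the one with twice the Euler number. So by~\eqref{eq:conditions} there is a standard map
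\[
f_0\colon\nu F\longrightarrow\pi^*\nu(B\cup B')\longrightarrow\nu(B\cup B').
\]

Next we adjust spin structures. The class $w_2(W)$ is the image of the mod $2$ Thom class of $F$. Hence $W\setminus F$ has a spin structure $\mathfrak s$ whose relative obstruction is this Thom class, that is, which extends over no normal disk of $F$. The spin structure on $\nu F\setminus F$ pulled back by $f_0$ does not extend over the normal disks either, because the derivative of $z^2$ has winding number one. So the two differ by a class in $H^1(F;\Z/2)$. Represent its dual by an embedded closed $1$-manifold $c\subset F$. Consider the automorphism of $\pi^*\nu(B\cup B')$ that rotates the fibers through a full turn as one crosses $c$. It is well defined even if $c$ is one-sided, because along $c$ the coorientation of $c$ and the orientation of the fibers reverse together. Inserting this automorphism into $f_0$ changes the pulled back spin structure by the dual of $c$. We may thus assume that it equals $\mathfrak s$.

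Let $E\to W$ be the bundle obtained by gluing $f_0^*TS^4$ over $\nu F$ to $T(W\setminus F)$ by means of $df_0$. It is identified with $TW$ away from $F$. So $p_1(E)[W]-p_1(TW)[W]$ is a relative characteristic number of $\nu F$, and it is multiplicative under finite covers of $F$. To compute it we may assume that $F$ is oriented, with normal line bundle $N$. Over $\nu F$ the two bundles are then $TF\oplus N^2$ and $TF\oplus N$, identified by multiplication with the tautological section of $N$. The difference is $(2^2-1)e(F)$. Therefore
\[
p_1(E)[W]=3\sigma(W)+3e(F)=0.
\]

The splitting $TS^4\oplus\R=\R^5$ trivializes $E\oplus\R$ over $\nu F$. The spin structure of this trivialization extends over $W$, and $\pi_2(\SO(5))=0$. So the trivialization extends over the $3$-skeleton. The last obstruction lies in $H^4(W,\nu F;\pi_3(\SO(5)))=\Z$ and equals $\pm\frac12p_1(E)[W]=0$. Hence the trivialization extends over $W$, and we may take it to be orthogonal. The unit section of the summand $\R$ now defines a map $f\colon W\to S^4$ extending $f_0$. Its orthogonal complement gives an isomorphism $E\cong f^*TS^4$ that is the identity over $\nu F$. Over $W\setminus F$ this is the required formal immersion.
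\end{proof}

\subsection{Finitely many wrinkles}
Let $D_R\subset\R^4$ be the closed ball of radius $R$, and let $N_\delta(K)$ be the open $\delta$-neighborhood of a set $K$. We regard the two parts of a formal immersion $(f,\Phi)$ of $D_3$ as maps to $\R^5$ and to $\operatorname{Hom}(\R^4,\R^5)$. We call it \emph{$L$-bounded} if
\[
\|f\|_{C^2}\leq L,\qquad \|\Phi\|_{C^1}\leq L,\qquad\|\Phi^{-1}\|_{C^0}\leq L.
\]

\begin{lem}\label{lem:local}
Given $L,\delta>0$ and an arrangement $\A$, there are $L',\delta'>0$ and an arrangement $\A'$, obtained from $\A$ by adding unknotted spheres, with the following property. Let $K\subset D_3$ be closed, put $K'=K\cup D_1$, and let $(f,\Phi)$ be an $L$-bounded formal immersion of $D_3$ that is holonomic on $N_\delta(K)\setminus K$. Then there is an $L'$-bounded formal immersion $(f',\Phi')$ of $D_3$ such that
\begin{enumerate}[(i)]
\item it agrees with $(f,\Phi)$ near $K$ and outside $D_2$,
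\item it is holonomic on $N_{\delta'}(K')\setminus K'$, and
\item $f'$ is wrinkled on $N_{\delta'}(K')\setminus K$, with wrinkles in $D_1$ and cusp spheres in $\A'$.
\end{enumerate}
\end{lem}

\begin{proof}
We compare triples $(f,\Phi,K)$ as in the statement by the $C^1$-distance of the maps $f$, the $C^0$-distance of the maps $\Phi$, and the Hausdorff distance of the sets $K$. The empty set is treated as an isolated point. Let $\theta<\delta/10$ be a small positive number, depending only on $L$ and $\delta$, to be fixed below. By the Arzel\`a--Ascoli theorem there are finitely many such triples, called \emph{models}, such that every triple is $\theta$-close to one of them.

First we treat a model $(f_0,\Phi_0,K_0)$. Choose a compact codimension-$0$ submanifold $M\subset D_3$ with
\[
N_{\delta/2}(K_0)\subset M\subset N_{3\delta/4}(K_0)
\]
whose boundary is transverse to $\partial D_1$. Apply Theorem~\ref{thm:SH} to $\partial D_1\setminus\Int M$, and then Theorem~\ref{thm:EM} to $D_1\setminus\Int M$. We get a formal immersion $(f_1,\Phi_1)$ that differs from the model only on a compact subset of $\Int D_{3/2}\setminus M$. It is holonomic near the boundary of $D_1\setminus\Int M$, and $f_1$ is wrinkled on this set. By Remark~\ref{rem:general}, we may assume that $\A$ and the cusp spheres of all models together form an arrangement $\A'$.

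Now let $(f,\Phi,K)$ be $\theta$-close to this model. Choose $\rho\colon D_3\to[0,1]$ with $\rho=1$ on $D_{3/2}\setminus N_{\delta/2}(K_0)$ and with $\rho=0$ on $N_{\delta/4}(K_0)$ and outside $D_2$. Its $C^2$-norm can be bounded in terms of $\delta$. Put
\[
\tilde f=\frac{(1-\rho)f+\rho f_0}{|(1-\rho)f+\rho f_0|},\qquad
\tilde\Phi=d\tilde f+\operatorname{pr}\big((1-\rho)(\Phi-df)+\rho(\Phi_0-df_0)\big),
\]
where $\operatorname{pr}$ is the orthogonal projection to $T_{\tilde f}S^4$. The $C^0$-norm of $\tilde\Phi-\Phi$ is at most $\theta$ times a constant depending on $L$ and $\delta$. We fix $\theta$ so small that $(\tilde f,\tilde\Phi)$ is a formal immersion with $\|\tilde\Phi^{-1}\|\leq2L$. It is then bounded in terms of $L$ and $\delta$. It equals $(f,\Phi)$ where $\rho=0$ and equals the model where $\rho=1$. It is holonomic wherever both of these are. In particular, it is holonomic on $N_{4\delta/5}(K_0)\setminus K$.

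Define $(f',\Phi')$ to be $(f_1,\Phi_1)$ on $D_{3/2}\setminus M$ and $(\tilde f,\tilde\Phi)$ elsewhere. Then (i) holds. Properties (ii) and (iii) hold as soon as $\delta'<\min(\delta/4,1/2)$ and $(f_1,\Phi_1)$ is holonomic on $N_{\delta'}(\partial D_1)\setminus M$. Since there are finitely many models, $L'$ and $\delta'$ can be chosen uniformly.
\end{proof}

\begin{prop}\label{prop:arrangement}
There is an arrangement $\A$, consisting of $B$, $B'$ and a non-empty finite set of unknotted spheres, such that every $W$ is the total space of a cover over $\A$ whose branch set contains $B\cup B'$.
\end{prop}

\begin{proof}
We call a constant \emph{uniform} if it does not depend on $W$. Take $F$ and $(f,\Phi)$ from Proposition~\ref{prop:formal}, and let $g$ be the pullback of the round metric under $\Phi$. Let $t$ be the radial coordinate of $\nu(B\cup B')$, scaled to have values in $[0,5]$. We pull it back to $\nu F$ and extend it to $W$ by the constant $5$. On $\{0<t<5\}$ the map $f$ is a local isometry to $S^4$.

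\emph{Rescaling.} Fix a function $\kappa\colon[0,5]\to[0,1]$ that is $0$ on $[0,2]$ and $1$ on $[3,5]$. For $0<\eta<1$ put
\[
r=1-(1-\eta)\,\kappa(t).
\]
We replace $\Phi$ by $\Phi/r$, keeping the metric $g$. The new formal immersion is still holonomic on $\{0<t<2\}$. For $x\in\{t\geq1\}$ choose an oriented orthonormal frame at $x$ and define
\[
\varphi_x\colon D_{10}\longrightarrow W\setminus F,\qquad \varphi_x(\xi)=\exp_x\big(\e\,r(x)\,\xi\big).
\]
We claim that there are uniform constants $\e$ and $L_0$ such that the following holds if $\eta$ is small enough, depending on $W$.
\begin{itemize}
\item Each $\varphi_x$ is an embedding, and it distorts lengths by a factor of at most $1.1$ with respect to the metric $h=g/(\e r)^2$.
\item The first and second derivatives of all transition maps are bounded by $L_0$.
\item The formal immersion $(f,\Phi/r)$ is $L_0$-bounded in every chart.
\end{itemize}
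Indeed, if $t(x)\leq4$, then $f\circ\varphi_x$ is a normal chart of the round sphere, rescaled by $\e r(x)\leq\e$. On this region $r$ is the pullback of a function on $S^4$ whose derivatives are bounded independently of $\eta$. So the $k$-th derivative of $(r\circ\varphi_x)/r(x)$ is $O(\e^kr(x)^{k-1})$. This gives the three properties for these charts, with a small uniform $\e$ and for all $\eta$. If $t(x)\geq7/2$, then $r=\eta$ on the chart. As $\eta\to0$, the metric $\varphi_x^*h$ tends to the Euclidean metric, the transition maps approach Euclidean isometries, and the formal immersion approaches a constant map together with $\e$ times a linear isometry. This convergence holds with all derivatives and uniformly in $x$, by compactness. For small $\e$, any two overlapping charts belong to a common one of these two regimes. This proves the claim.

\emph{Coloring.} Choose a maximal subset $\{x_i\}$ of $\{t\geq1\}$ whose points have $h$-distance at least $1/2$, and write $\varphi_i=\varphi_{x_i}$. The balls $\varphi_i(D_1)$ cover $\{t\geq1\}$. If $\varphi_j(D_3)$ meets $\varphi_i(D_3)$, then $x_j\in\varphi_i(D_8)$. By comparing volumes in $D_{10}$, the number of such $j$ is uniformly bounded. So we can color the charts with a uniform number $\ell$ of colors such that the sets $\varphi_i(D_3)$ of one color are disjoint. For $0\leq c\leq\ell$ let $K_c$ be the union of $\{t\leq1\}$ and all $\varphi_i(D_1)$ of color at most $c$.

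\emph{Induction.} We show that there are uniform constants $L_c,\delta_c$, an arrangement $\A_c$ independent of $W$, and a formal immersion of $W\setminus F$ with these properties:
\begin{itemize}
\item it is $L_c$-bounded on $D_3$ in every chart $\varphi_i$,
\item it is holonomic on $N_{\delta_c}(K_c)\setminus K_c$, where distances are measured with $h$, and
\item its underlying map is the standard map on $K_0\setminus F$ and is wrinkled near $K_c\setminus F$, with wrinkles in $K_c$ and cusp spheres in $\A_c$.
\end{itemize}
For $c=0$ we take $(f,\Phi/r)$ and $\A_0=\{B,B'\}$. To pass from $c$ to $c+1$, apply Lemma~\ref{lem:local} in all charts of color $c+1$, with $K=D_3\cap\varphi_i^{-1}(K_c)$ and with the data $L_c$, $\delta_c/2$ and $\A_c$. These data do not depend on $W$ or $i$, so neither does the resulting arrangement $\A_{c+1}$. The changes are supported in the disjoint balls $\varphi_i(D_2)$. The bounds on the transition maps and on the distortion turn $L'$ and $\delta'$ into uniform constants $L_{c+1}$ and $\delta_{c+1}$.

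Since $K_\ell=W$, we end with a map $W\to S^4$ that is standard near $F$ and wrinkled elsewhere, with all cusp spheres in $\A=\A_\ell$. Applying Lemma~\ref{lem:trade} to every wrinkle gives a cover over $\A$. It preserves the orientation, because it does so near $F$ and its set of regular points is connected. Adding an unused sphere to $\A$ does no harm, so we may assume that there is at least one.
\end{proof}

\subsection{The surface}\label{sec:surface}
We call the spheres of $\A$ \emph{old}. Apply Proposition~\ref{prop:formal} to $S^4$, with degree one over $B$, and then apply Theorem~\ref{thm:EM}, Remark~\ref{rem:general} and Lemma~\ref{lem:trade}. This gives an arrangement $\A^+$, obtained from $\A$ by adding some \emph{new} unknotted spheres, and a cover
\[
q\colon S^4\longrightarrow S^4
\]
over $\A^+$. It has multiplicity one on $B$ and on each new sphere, and multiplicity zero on each old sphere. For every sphere $A\in\A^+$ we also have the double cover $q_A\colon S^4\to S^4$ branched over $A$.

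Choose $Q$, $y$, $U$ and $V$ for $\A^+$ as in Lemma~\ref{lem:switch}. We make the following choices, with all paths and loops in the complement of $|\A^+|\cup\Int Q$, except for endpoints on $|\A^+|$.

Choose paths from $y$ to $B$ and to each sphere $A$, ending away from the nodes. They determine meridians $\mu_B$ and $\mu_A$. Order the two sheets of $q$ that are exchanged by $\mu_B$. For a new sphere $A$, order also the two sheets of $q$ that are exchanged by $\mu_A$. Since the total space of $q$ is connected, there is a loop $\lambda_A$ that takes the first sheet for $\mu_B$ to the first sheet for $\mu_A$. For an old sphere let $\lambda_A$ be constant.

Any two members $A$ and $C$ of $\A^+$ have an even number of common nodes, because $H_2(S^4;\Z/2)=0$. We group these nodes in pairs. In case (2) we orient all members and pair nodes of opposite signs. For a pair $x,x'\in A\cap C$ choose paths from $y$ to $x$ and to $x'$. They determine meridians $a,c$ of $A,C$ at $x$, and meridians $a',c'$ at $x'$. Since $A$ and $C$ are connected, there are loops $\alpha$ and $\beta$ with
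\begin{equation}\label{eq:conj}
\alpha^{-1}a\,\alpha=(a')^{\pm1},\qquad\beta^{-1}c\,\beta=(c')^{\pm1}
\end{equation}
in $\pi_1(S^4\setminus|\A^+|,y)$.

We describe an arc by its endpoints and a word. The arc follows the chosen path from its initial point to $y$, then the loops in the word, and then the chosen path to its terminal point. We use the following arcs.
\begin{enumerate}[(T1)]
\item For each pair of nodes $x,x'\in A\cap C$ reserve eight switches $s_k,s_k'$, where $1\leq k\leq4$. Take the arc from $x$ to $x'$ with word
\[
s_1s_2s_3s_4\,s_1's_2's_3's_4'.
\]
\item For the same pair, and with the same switches, take an arc from $A$ to $A$ and an arc from $C$ to $C$ with the respective words
\[
s_1\,\alpha\,s_1'\,\alpha^{-1}\qquad\text{and}\qquad s_3\,\beta\,s_3'\,\beta^{-1}.
\]
All four endpoints lie close to $x$ and are reached along the path to $x$. So the meridian is $a$ at both ends of the first arc, and $c$ at both ends of the second.
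\item For each sphere $A\in\A^+$ reserve four further switches $t_1,t_2,t_1',t_2'$. Take the arc from $B$ to $A$ with word
\[
t_1t_2\,\lambda_A\,t_1't_2'.
\]
\end{enumerate}
Different pairs of nodes and different spheres use different switches, and $n$ denotes their total number. After a small perturbation the arcs are embedded and disjoint. We attach double tubes along the arcs (T1) and tubes along the arcs (T2) and (T3). In case (2) we attach them compatibly with the orientations.

All nodes have now disappeared, and all spheres of $\A^+$ have been joined to $B$. Together with $U$ and $V$ we obtain an embedded surface. In case (1) it has four components, and we call it $S$. In case (2) it is orientable and has three components, and we call it $\Sor$. None of the choices depends on $W$.

\subsection{The covers}\label{sec:covers}
Let $p\colon W\to S^4$ be a cover from Proposition~\ref{prop:arrangement}. We regard it as a cover over $\A^+$ with multiplicity zero on the new spheres.

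\emph{Equalizing the multiplicities.} A \emph{cluster} consists of one transposition of $\mu_B$ and one transposition of $\mu_A$ for every sphere $A\in\A^+$. We complete each transposition of these meridians in $p$ to a cluster by adding components to the cover.
\begin{itemize}
\item For each transposition of $\mu_B$ in $p$, add a copy of $q_A$ for every sphere $A$.
\item For each transposition of $\mu_A$ in $p$, where $A$ is necessarily old, add a copy of $q$ and a copy of $q_C$ for every old sphere $C\neq A$.
\end{itemize}
We obtain a cover $Y\to S^4$ over $\A^+$, where $Y$ is the disjoint union of $W$ and some $4$-spheres. All transpositions of $\mu_B$ and of the $\mu_A$ in this cover are partitioned into clusters. From now on each transposition under consideration is given an order of its two sheets. For $\mu_B$ and the $\mu_A$ in the copies of $q$ we use the orders fixed in Section~\ref{sec:surface}.

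\emph{Setting the switches.} To \emph{bridge} a sheet $i$ of $Y$ to a sheet $i'$ of $Y$ through switches $(s,s')$ means to add a trivial sheet $j$, to put the transposition $(i\ j)$ into the involution of $s$, and to put $(j\ i')$ into the involution of $s'$. Every bridge has its own sheet $j$. We build the following bridges.

Consider a pair of nodes, with the notation of (T1). For each transposition $(i_1\ i_2)$ of $a$ and for $k=1,2$, bridge $i_k$ to $i_k\alpha$ through $(s_k,s_k')$. For each transposition $(i_1\ i_2)$ of $c$ and for $k=1,2$, bridge $i_k$ to $i_k\beta$ through $(s_{k+2},s_{k+2}')$.

Consider a sphere $A$, with the notation of (T3), and a cluster. Let $(i_1\ i_2)$ and $(i_1'\ i_2')$ be the transpositions of $\mu_B$ and $\mu_A$ in this cluster. Bridge $i_2$ to $i_2'$ through $(t_2,t_2')$. If the two transpositions lie in different components of $Y$, bridge also $i_1$ to $i_1'$ through $(t_1,t_1')$. Otherwise $A$ is new and both lie in one copy of $q$, so that $i_1\lambda_A=i_1'$.

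In all cases we call the bridge starting at $i_1$ the \emph{first} bridge and the one starting at $i_2$ the \emph{second} bridge. The transpositions assigned to one switch are disjoint, so Lemma~\ref{lem:switch} applies. In the resulting total space $Y'$, the trivial sheet of a bridge and its two necks form one copy of $S^3\times[0,1]$. Thus $Y'$ is obtained from $Y$ by attaching one such copy for each bridge.

\emph{Lifting the arcs.} The loops $\alpha$, $\beta$ and $\lambda_A$ fix all added sheets, and their lifts meet no neck. The meridians of $\A^+$ have the same transpositions in $Y'$ as in $Y$.

For an arc (T1), property~\eqref{eq:disjoint} at $x$ shows that the involutions of $s_1,\dots,s_4$ have disjoint supports. By~\eqref{eq:conj} and by~\eqref{eq:disjoint} at $x'$, the same holds for $s_1',\dots,s_4'$. So for a transposition $(i_1\ i_2)$ of $a$, the lift starting at $i_k$ crosses its own bridge once, meets no other bridge, and ends at $i_k\alpha$. The same holds for $c$, with $\beta$ in place of $\alpha$. By~\eqref{eq:conj} the arc is admissible. The circle of each transposition crosses its first and its second bridge once.

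For the arc (T2) on $A$ and a transposition $(i_1\ i_2)$ of $a$, the lift starting at $i_1$ crosses the first bridge to $i_1\alpha$ and returns to $i_1$ along $\alpha^{-1}$. The lift starting at $i_2$ goes to $i_2\alpha$ and back without meeting any bridge. So the arc is admissible, and the circle of each transposition crosses only its first bridge, once. The arc on $C$ is treated in the same way.

For an arc (T3) and a cluster, the lift starting at $i_k$ ends at $i_k'$. It crosses its own bridge once if that bridge was built, and it meets no other bridge. Since the clusters partition the transpositions, the arc is admissible.

\emph{The total space.} By Lemma~\ref{lem:tube} we get a branched cover with branch set in $S$, respectively $\Sor$. Its total space is obtained from $Y'$ by surgery on all the circles just described. Each second bridge is crossed by exactly one circle, and each circle over an arc (T1) or (T3) crosses exactly one second bridge. We cancel these circles against the second bridges by Lemma~\ref{lem:cancel}. This does not affect the circles over the arcs (T2). In the same way, those then cancel the first bridges that belong to pairs of nodes.

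What remains is $Y$ together with the first bridges that belong to clusters. The bridges of one cluster join the component containing its transposition of $\mu_B$ to each of the other components involved in the cluster, exactly once. One of the components involved is $W$, and the others belong to no other cluster. So the remaining bridges join the components of $Y$ along a tree. The total space is therefore the connected sum of $W$ with $4$-spheres, which is $W$.

The cover is branched along the components that come from $B$ and $B'$, because $p$ is. It is branched along $U$ and $V$, because there is at least one bridge. So its branch set is the whole surface, and its local degrees are at most $n+1$. This proves Theorem~\ref{thm:A}(1) and~(2), together with the last sentence of the theorem.

\subsection{The number of components}\label{sec:lower}
Let $S'\subset S^4$ be an embedded surface such that every closed connected $4$-manifold of signature zero is a branched cover with branch set in $S'$. We first show that at least two components of $S'$ are spheres.

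Consider such a cover of degree $d$ with total space $W=\#_2(S^1\times S^3)$. Let $P$ be a component of $S'$ that is a projective plane. Then $e(P)=\pm2$ by the Whitney--Massey theorem~\cite{Ma69}. A component $R$ over $P$ has $e(R)\neq0$ by~\eqref{eq:e}. Since $H_2(W;\Z)=0$, it is not a sphere, so $d_R=1$. Since $H_2(W;\Z/2)=0$, the number $e(R)=\pm2/k_R$ is even, so $k_R=1$. Thus only spheres make negative contributions to the right-hand side of~\eqref{eq:chi}, and each sphere of $S'$ contributes at least $-2(d-1)$. As $\chi(W)=-2$, there are at least two of them.

Suppose that all components of $S'$ are spheres. For any cover with branch set in $S'$, comparing $TW$ with the pullback of $TS^4$ shows that $w_2(W)$ is dual to $\sum(k_R-1)[R]$. All $R$ are spheres, so $W$ is spin if it is aspherical. But there are closed oriented flat $4$-manifolds without a spin structure~\cite{PS10}, and they have signature zero. Hence $S'$ has at least three components.

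Finally, suppose that $\C P^2$ and $\overline{\C P}{}^2$ are branched over $S'$ as well. By~\eqref{eq:e} and~\eqref{eq:sigma}, $S'$ then has a component with negative and a component with positive normal Euler number. Neither is a sphere, so $S'$ has at least four components. This completes the proof of Theorem~\ref{thm:A}.\qed

\section{Applications and Examples}\label{sec:ex}

\subsection{A universal trisection diagram}
In this subsection the three sectors of a trisection may have different genera. Trisections lift to branched covers when the branch surface is in bridge position, see~\cite{MZ17,BCKM24}. Applied to $S$, this gives the following.

\begin{cor}\label{cor:trisection}
There are a finite set $P\subset S^2$ and three systems $\alpha,\beta,\gamma$ of disjoint simple closed curves in $S^2\setminus P$ with the following property. Every closed connected oriented $4$-manifold has a trisection diagram whose surface is a cover of $S^2$ branched over $P$, and whose three systems of curves consist of diffeomorphic lifts of curves of $\alpha$, $\beta$ and $\gamma$, respectively. In particular, the number of intersection points on each curve of the diagram is bounded independently of the manifold.
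\end{cor}

\begin{proof}
By~\cite{MZ17} we can isotope $S$ into bridge position with respect to the genus-$0$ trisection of $S^4$. It then meets each of the three $4$-balls in trivial disks, each of the three $3$-balls in trivial arcs, and the central sphere in a finite set $P$. In each $3$-ball choose disjoint disks that miss the arcs and separate them from each other. Let $\alpha$, $\beta$ and $\gamma$ be their boundaries.

Let $W\to S^4$ be a cover with branch set $S$. The group $\pi_1(S^2\setminus P)$ surjects onto the fundamental group of the complement of $S$ in each of the six balls, and hence onto $\pi_1(S^4\setminus S)$. So the preimages of the central sphere and of the six balls are connected. The chosen disks lift diffeomorphically. Their lifts cut the preimage of a $3$-ball into covers of balls branched over at most one trivial arc, and these covers are balls. So this preimage is a handlebody, and a subset of the lifted disks is a cut system for it. The same argument, one dimension higher, shows that the preimages of the $4$-balls are $1$-handlebodies.
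\end{proof}

\subsection{Open books and bundles}

\begin{ex}
Every closed $4$-dimensional open book and every closed $3$-manifold bundle over $S^1$ has signature zero. So all closed manifolds trisected in~\cite{KS23}, for all pages and all monodromies, are branched over the one orientable surface $\Sor$. This includes the spin and the twisted spin of every closed oriented $3$-manifold. The same surface also carries the products of two closed oriented surfaces of genus at least two, which admit no open book~\cite{Ka25}.
\end{ex}

\subsection{Local degree two}
In Theorem~\ref{thm:A}, local degrees larger than two occur only over the sphere $V$. They can be avoided.

\begin{cor}
There is a surface in $S^4$ with five components over which every closed connected oriented $4$-manifold is branched with all local degrees at most two. No surface with fewer components has this property.
\end{cor}

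\begin{proof}
In Lemma~\ref{lem:switch} replace $V$ by two unknotted spheres in disjoint balls. Let their meridians act on the second index $k\in\{0,\dots,n\}$ of the sheets by $(0\ 1)(2\ 3)\cdots$ and by $(1\ 2)(3\ 4)\cdots$. The resulting necks join the sheets $(i,0),\dots,(i,n)$ along a path, so they again only form connected sums with $4$-spheres. In the $k$-th switch replace $v^k$ by the alternating word of length $k$ that takes $0$ to $k$. The rest of the construction is unchanged.

If all local degrees are at most two, then each sphere contributes at least $-d$ to the right-hand side of~\eqref{eq:chi}. The argument of Section~\ref{sec:lower} then shows that at least three spheres are needed, in addition to the two non-orientable components.
\end{proof}

\end{document}
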